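\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\calclayout

\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fI}{\mathfrak I}
\newcommand{\rb}{\overline\rho}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

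\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Multiplicity one for torsion classes on $\GL(n)$]{Multiplicity one for torsion classes on $\GL(n)$\\and\\$p$-adic $L$-functions on Galois deformation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an integral $R=\mathbb T$ theorem for Hida's nearly ordinary Hecke algebra of $\GL(n)$ over CM fields, for all $n$, and show that top degree cohomology is free of rank one over it. We assume that $p$ splits completely, that the residual representation has large image and is generic at $p$, and that the level is minimal. Neither self-duality nor a lift to characteristic zero is required. As an application, we obtain Januszewski's freeness conjecture under these hypotheses, so that his Rankin--Selberg $p$-adic $L$-function for $\GL(n+1)\times\GL(n)$ is a function on a Galois deformation space.
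\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section*{Introduction}

Let $F$ be an imaginary CM field of degree $2f$ with maximal real subfield $F^+$, let $n\geq2$, and let $p>2n+1$ be a prime which splits completely in $F$. Put
$$
d=fn^2,\qquad q_0=f\,\frac{n(n-1)}2,\qquad l_0=fn-1 .
$$
The locally symmetric spaces $X(K)$ for $\GL(n)$ over $F$ have dimension $d-1=2q_0+l_0$, and cusp forms contribute to their cohomology in the degrees $q_0,\dots,q_0+l_0$. We study Hida's universal nearly ordinary cohomology \cite{Hida}
$$
\HH^q\;=\;\varprojlim_\alpha H^q_{\rm ord}(X(K_{\alpha,\alpha});\OO/p^\alpha\OO)
$$
of tame level $K_1(\nn)$, as a module over the Hecke algebra $\mathbf h^q$ which acts faithfully on it.

Januszewski \cite{Jan} interpolated the Rankin--Selberg $L$-values for $\GL(n+1)\times\GL(n)$ in Hida families by an element of top degree cohomology. To turn this element into a function one needs that cohomology to be free of rank one over the Hecke algebra, which is his Conjecture 6.4. To make it a function of a Galois representation one also needs an $R=\mathbb T$ theorem. The difficulty is that $\HH^q$ may consist of torsion classes which are not congruent to any cusp form. Then the multiplicity one theorem for automorphic forms on $\GL(n)$ says nothing about it. In this paper we prove both statements for every $n$.

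\medskip\noindent{\bf Multiplicity one.}
Let $\mm$ be a maximal ideal in the support of $\bigoplus_q\HH^q$, with residue field $k$. By Scholze \cite{Sch}, it has a Galois representation $\rb:G_F\to\GL_n(k)$. At each $v\mid p$, the $U_p$-operators and diamond operators define characters $\overline\chi_{v,1},\dots,\overline\chi_{v,n}$ of $G_{F_v}$, cf.\ \eqref{eq:chi}. Write $\epsilon$ for the cyclotomic character. We consider the following hypotheses.
\begin{itemize}
\item[(i)] $\rb$ has large image in the sense of Definition \ref{def:large}.
\item[(ii)] $\overline\chi_{v,i}/\overline\chi_{v,j}\notin\{1,\overline\epsilon\}$ for all $v\mid p$ and $i<j$.
\item[(iii)] $\nn$ divides the prime-to-$p$ Artin conductor of $\rb$. Every $v\mid\nn\nn^c$ is split over $F^+$ and satisfies $H^0(F_v,\ad\rb(1))=0$.
\end{itemize}
Hypothesis (i) holds, for example, if $\rb$ has values in $\GL_n(\FF_p)$ and the image of $(\rb,\rb^c)$ over the Galois closure of $F$ contains $\SL_n(\FF_p)^2$. Hypothesis (iii) is empty in tame level one. Our main result is the following (cf.\ section \ref{sec:end}).

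\begin{introtheorem}\label{thm:A}
Assume {\rm(i)}, {\rm(ii)} and {\rm(iii)}. Then $\rb$ is unramified outside $p\nn\nn^c$, and at each $v\mid p$ it is conjugate to an upper triangular representation with diagonal $(\overline\chi_{v,i})_i$. Let $R$ be the universal ring for deformations of $\rb$ of this shape.
\begin{itemize}
\item[(a)] There is an isomorphism $R\cong\mathbf h^{q_0+l_0}_\mm$. It sends the diagonal characters at $p$ to the characters \eqref{eq:chi}. It sends the characteristic polynomial of $\Frob_v$ to the Hecke polynomial, for all $v$ split over $F^+$ and prime to $p\cdot{\rm disc}(F)\cdot N\nn$.
\item[(b)] The module $\HH^{q_0+l_0}_\mm$ is free of rank one over $R$.
\end{itemize}
\end{introtheorem}

In the course of the proof we also show that the cohomology at $\mm$ vanishes outside the degrees $q_0,\dots,q_0+l_0$. Specializing Theorem \ref{thm:A} gives

\begin{introtheorem}\label{thm:B}
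Assume {\rm(i)}, {\rm(ii)} and {\rm(iii)}.
\begin{itemize}
\item[(a)] The eigenspace $H^{q_0}_{\rm ord}(X(K_{1,1});k)[\mm]$ is one-dimensional.
\item[(b)] For every classical weight $x:\Lambda\to\OO$ of the Iwasawa algebra, the integral nearly ordinary cohomology of weight $x$ and degree $q_0+l_0$, localized at $\mm$, is isomorphic to $R\otimes_{\Lambda,x}\OO$.
\item[(c)] Every $\overline\QQ_p$-point of $R$ of classical weight comes from a regular algebraic cuspidal automorphic representation of $\GL(n)$ over $F$.
\end{itemize}
\end{introtheorem}

Calegari and Geraghty \cite{CG} showed that $R=\mathbb T$ and freeness follow from two conjectures: the vanishing just mentioned, and local-global compatibility for Galois representations over the full integral Hecke algebra. The nearly ordinary version of their method is due to Khare and Thorne \cite{KT}; see also \cite{HT} in characteristic zero. Even granting these conjectures, the method determines the rank of the free module only by means of a characteristic zero lift, cf.\ \cite{CG,IKM}.

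Nearly ordinary local-global compatibility was proved in \cite{ACC} modulo a nilpotent ideal, and the automorphy lifting theorems there start from a cusp form. For split $p$ the nilpotent ideal was removed from Scholze's construction in \cite{CGH}, but without compatibility at $p$. The recent work \cite{AHTW} gives semisimplified compatibility at $p$ in characteristic zero without residual hypotheses, and for torsion classes up to a bounded error.

\medskip\noindent{\bf Rankin--Selberg $p$-adic $L$-functions.}
In the next statement $\HH$, $\mathbf h$, $q_0$ and $l_0$ refer to $\GL(n+1)\times\GL(n)$ in tame level one, as in \cite{Jan}, and $n=1$ is allowed (cf.\ section \ref{sec:L}).

\begin{introtheorem}\label{thm:C}
Let $p>2n+3$ split completely in $F$. Let $\mm$ be a maximal ideal whose components $\mm_{n+1}$ and (if $n>1$) $\mm_n$ satisfy {\rm(i)} and {\rm(ii)}. Then Conjecture 6.4 of \cite{Jan} holds for $\mm$: the module $\HH^{q_0+l_0}_{\mm^\vee}$ is free of rank one over $\mathbf h^{q_0+l_0}_{\mm^\vee}$. This algebra is the completed tensor product $R_{n+1}\widehat\otimes_\OO R_n$ of the deformation rings attached to $\mm_{n+1}^\vee$ and $\mm_n^\vee$. Hence there is an element
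$$
L_p\;\in\;R_{n+1}\widehat\otimes_\OO R_n,
$$
canonical up to a unit, with the following property. If $\xi$ is a classical point of balanced weight for which $s=\frac12$ is critical, then the value of $L_p$ at $\xi^\vee$ is a $p$-adic unit times $\int d\mu_{\Pi_\xi\widehat\otimes\Sigma_\xi}$.
\end{introtheorem}

Here $\mu_{\Pi\widehat\otimes\Sigma}$ is the measure of \cite[Theorem 6.1]{Jan}, which interpolates the twisted critical values of $L(s,\Pi\widehat\otimes\Sigma)$.

We do not prove the conjecture in full. Totally real fields are not treated, and (i) excludes the cases where $\rb^c$ is a twist of $\rb$ or of $\rb^\vee$. We use Mok's classification \cite{Mok} for quasi-split unitary groups, as does \cite{Sch} for general $F$, and so we inherit its reliance on the stabilization of the twisted trace formula.

\medskip\noindent{\bf The method.}
Although $\rb$ need not lift to a cusp form, its sum with its conjugate dual does lift to cusp forms on $U(n,n)$, after a twist. The degree shifting of \cite{ACC} makes each $\HH^q_\mm$ a quotient of the middle degree cohomology of a unitary Shimura variety. The latter has multiplicity $\binom{2n}{n}^f$. We use the action of $G_\QQ$ on it to cut out a direct summand of generic rank one which still surjects onto $\HH^q_\mm$. Since $G_\QQ$ acts on the boundary through an abelian quotient, the same action removes the nilpotent ideal.

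The unitary deformation ring is residually reducible and in general singular. We patch the rank one summand and localize it at a twist of $\rb$ by a character with values in $k[[t]]$. For a suitable character the patched ring is regular at this point. Twisting does not change the number of generators of $\HH^{q_0+l_0}_\mm$, so this number is one.

Several of these ideas have precedents. The comparison of Galois actions on cuspidal and boundary cohomology is modelled on Harder--Pink \cite{HP}, and the boundary of $U(n,n)$ was studied as a Galois module by Gholami \cite{Gho}. Reducibility ideals are used as in \cite{BC1}, and congruence relations as in \cite{Nek}. Patching at a prime of characteristic $p$ goes back to Skinner--Wiles \cite{SW}. Lowering Selmer ranks by ramified twists follows Mazur--Rubin \cite{MR}.

\medskip\noindent{\bf Outline of the paper.}
Section \ref{sec:hecke} sets up Hecke algebras and deformation rings for $\GL(n)$. Section \ref{sec:unitary} treats the cohomology of $U(n,n)$. In section \ref{sec:galois} we determine the Galois action on it and deduce local-global compatibility. Section \ref{sec:selmer} constructs the twisting characters. Theorems \ref{thm:A} and \ref{thm:B} are proved in section \ref{sec:patching}, and Theorem \ref{thm:C} in section \ref{sec:L}.

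\section*{Notation}

\noindent{\bf Fields.} We write $c$ for complex conjugation and $F'$ for the Galois closure of $F$ over $\QQ$. The residue field at $v$ is $k_v$, of cardinality $q_v$. Class field theory sends uniformizers to geometric Frobenius elements $\Frob_v$, and we use it to identify characters. The full cyclotomic character is $\chi_{\rm cyc}:G_\QQ\to\widehat\ZZ^\times$.

\noindent{\bf Coefficients.} $\OO$ is the ring of integers of a finite extension of $\QQ_p$, with residue field $k$. All our assertions may be checked after enlarging $\OO$, and we do so freely.

\noindent{\bf Groups.} $T$ is the diagonal torus. The group $K_{\alpha,\alpha}$ consists at $p$ of the matrices which are upper triangular unipotent modulo $p^\alpha$. The group $K_1(\nn)$ consists of the matrices with last row $(0,\dots,0,1)$ modulo $\nn$. The Iwasawa algebra $\Lambda$ is the completed group ring of the pro-$p$ part of $T(\ZZ_p)$. It is a power series ring in $2fn$ variables over $\OO$.

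Cohomology is orbifold cohomology. Let $q$ be a large prime which splits completely in $F$ and is a primitive root modulo $p$. As $p>2n+1$, adding full level at $q$ gives a neat Galois cover of degree prime to $p$. So results stated for neat level apply to all spaces below.

\section{Hecke algebras and deformation rings}\label{sec:hecke}

\subsection{Nearly ordinary cohomology}\label{sec:hida}
The torus $T(\QQ_p)$ acts on nearly ordinary cohomology through $U_p$-operators and diamond operators. If $\theta_{v,i}$ denotes the action of its $i$-th factor at $v$, we put
\begin{equation}\label{eq:chi}
\chi_{v,i}\;=\;\theta_{v,i}\,\epsilon^{1-i}.
\end{equation}
A \emph{classical weight} is a character of $\Lambda$ attached to a dominant algebraic weight and a Nebentypus. By Hida theory, $\HH^\bullet$ is the cohomology of a perfect complex of $\Lambda$-modules with a Hecke action in the derived category. Its specialization at a classical weight computes the nearly ordinary cohomology of that weight. Its reduction to $k$ computes $H^\bullet_{\rm ord}(X(K_{1,1});k)$. The same holds for $U(n,n)$, also with compact supports and for the boundary \cite[\S6]{KT}, \cite[\S5.2]{ACC}.

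At a maximal ideal with absolutely irreducible $\rb$, the boundary cohomology of $X(K)$ vanishes \cite[Theorem 4.2]{NT}, and its cohomology in characteristic zero is cuspidal \cite[\S2.4]{ACC}. Poincar\'e duality then pairs the mod $p$ cohomology at $\mm$ in degree $q$ with that at $\mm^\vee$ in degree $d-1-q$. Here $\mm^\vee$ has Galois representation $\rb^\vee\epsilon^{1-n}$ and characters $\overline\chi_{v,n+1-i}^{-1}\epsilon^{1-n}$. Hypotheses (i)--(iii) for $\mm$ imply those for $\mm^\vee$. We assume them until the end of section \ref{sec:patching}.

\begin{definition}\label{def:large}
We say that $\rb$ has \emph{large image} if the following hold over $\overline k$.
\begin{itemize}
\item[(L1)] $\rb\otimes\rb^c$ is irreducible on $G_{F'(\zeta_p)}$, and $\rb$ is not induced from a proper subgroup.
\item[(L2)] There is $\sigma\in G_{F'}$ with $\overline\epsilon(\sigma)\neq1$ such that $\rb(\tau\sigma\tau^{-1})$ is scalar for all $\tau\in G_\QQ$.
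\item[(L3)] For each simple submodule $W\subseteq\ad\rb$ there is $\sigma\in G_{F(\zeta_{p^\infty})}$ such that $W^\sigma\neq0$ and each of $\rb(\sigma)$, $\rb^c(\sigma)$ has $n$ distinct eigenvalues.
\end{itemize}
\end{definition}

\begin{remark}
In the example of the introduction, (L1) and (L3) hold because $\SL_n(\FF_p)$ is perfect, is generated by elements of order $p$, and contains regular diagonal elements. The image of $G_{F'}$ in the product of the projective conjugates of $\rb$ has abelianization of exponent dividing $n$, by Goursat's lemma. So $\overline\epsilon$ does not factor through it, which is (L2).
\end{remark}

\subsection{An auxiliary character}\label{sec:psi}
Let $S_0$ be a finite $c$-stable set of places split over $F^+$, containing those dividing $p\nn\nn^c$. Choose a prime $e>\max(p,2fn)$ which divides neither $[F':\QQ]$, nor the class number $h_F$, nor the orders of the images of $\rb$ and of the $\overline\chi_{v,i}$. The \emph{$e$-part} of an element of $\overline k{}^\times$ is its component of $e$-power order.

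\begin{lemma}\label{lem:psi}
There are arbitrarily large primes $\ell$ split completely in $F$, a place $\fl\mid\ell$, and a character $\psi:G_F\to\mu_e$ ramified exactly at $\fl$, such that $\psi\psi^c(\Frob_v)\neq1$ for all $v\in S_0$.
\end{lemma}

\begin{proof}
Let $\varpi_v$ generate $v^{h_F}$. The degree $[F'(\zeta_e):F]$ is prime to $e$. By Kummer theory and Chebotarev's theorem, there is therefore a place $\fl$ above a prime split in $F'(\zeta_e)$, at which all units are $e$-th powers and all $\varpi_v$ have the same non-trivial $e$-th power residue symbol. This symbol extends to a ray class character $\psi$ modulo $\fl$ of order $e$, and $\psi$ takes the same non-trivial value at all $v\in S_0$.
\end{proof}

Fix such a $\psi$, and an element $z_0$ of an inertia group above $\fl$ with $\psi(z_0)\neq1$. Put
$$
z=z_0^2\in G_{F'},\qquad \zeta=\psi(z),\qquad \rho_1=\rb\psi,\qquad \rho_2=\rho_1^{c\vee}\epsilon^{1-2n},\qquad \overline r=\rho_1\oplus\rho_2 .
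$$
Then $\overline r(z)=\diag(\zeta\mathbf1_n,\mathbf1_n)$. Let $L$ be the extension of $F'(\zeta_{p^\infty})$ cut out by $\overline r$. It is Galois over $F^+$.

Let $\mathcal V$ be the set of places of $F$ which are split over $F^+$ and prime to $p\ell\cdot{\rm disc}(F)\cdot N\nn$. Call $v\in\mathcal V$ \emph{good} if $\psi\psi^c(\Frob_v)\neq1$. Any element of $G_F$ can be multiplied by a power of $z$ so that $\psi\psi^c$ is non-trivial on it. Hence the Frobenius elements at good places are dense in every finitely ramified quotient of $G_F$ which is unramified at $\fl$.

Let $X$ be the disjoint union of the spaces of tame level $K_1(\nn')$, over all $\nn'$ with $\nn'\nn'^c=\nn\nn^c$. Let $C$ be its $\Lambda$-adic complex, localized at the eigenvalues of $\mm$ for $T(\QQ_p)$ and for the Hecke operators at $\mathcal V$ only. The complex $C_\mm$ which computes $\HH^\bullet_\mm$ is a non-zero direct summand of $C$.

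\subsection{Taylor--Wiles sets}
A \emph{Taylor--Wiles set of level $N\geq1$} is a finite $c$-stable set $Q$ of good places with $q_v\equiv1\pmod{p^N}$, at which $\rb(\Frob_v)$ has distinct eigenvalues, together with an ordering of these. Let $\Delta_Q$ be the $p$-part of $\prod_{v\in Q}(k_v^\times)^n$. Replace the level at $Q$ by the subgroup of the Iwahori subgroup with quotient $\Delta_Q$, and localize at the given ordering. This gives a perfect complex $C_Q$ of $\Lambda[\Delta_Q]$-modules with
\begin{equation}\label{eq:control}
C_Q\otimes^{\mathbf L}_{\OO[\Delta_Q]}\OO\;\cong\;C .
\end{equation}
This follows from the structure of the Iwahori--Hecke algebra at a regular character \cite[\S5]{KT}, \cite[\S6.5]{ACC}. The argument is local, and applies equally to $U(n,n)$ at split places.

A deformation of $\rb$ is \emph{of type $Q$} if it is unramified outside $p\nn\nn^cQ$, and preserves at each $v\mid p$ a full flag whose graded characters lift $\overline\chi_{v,1},\dots,\overline\chi_{v,n}$. By (ii) the flag is unique. We shall see in Corollary \ref{cor:residual} that $\rb$ is itself of type $\emptyset$. So there is a universal ring $R_Q$, and $R=R_\emptyset$. At $v\in Q$ every deformation is a sum of characters. The characters at $p$ and $Q$ make $R_Q$ a $\Lambda[\Delta_Q]$-algebra, by \eqref{eq:chi}.

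\begin{lemma}\label{lem:TW}
Every Taylor--Wiles set of level $N$ can be enlarged, by a number of places independent of $N$, to a Taylor--Wiles set $Q$ of level $N$ such that the tangent space of $R_Q$ has dimension $s=1+fn+n|Q|$.
\end{lemma}

\begin{proof}
We apply the Greenberg--Wiles formula to $\ad\rb$. The global term is $1$. By (ii), each of the $2f$ places above $p$ contributes $n(n+1)/2$. By (iii) the places dividing $\nn\nn^c$ contribute $0$. Each place in $Q$ contributes $n$, and each infinite place $-n^2$. The total is $s$, so it suffices to kill the dual Selmer group.

The element in (L2) is central in $\Gal(L/F)$ and acts on $\ad\rb(1)$ by a non-trivial scalar. So a non-zero class in $H^1(F,\ad\rb(1))$ is non-zero on $G_L$, and its values there span a non-zero submodule $W(1)$. Take $\sigma$ as in (L3) with $W^\sigma\neq0$, and multiply it by a power of $z$ so that $\psi\psi^c(\sigma)\neq1$. As $W\not\subseteq(\sigma-1)\ad\rb$, the class is non-zero on the group generated by $\gamma\sigma$ for some $\gamma\in G_L$. Chebotarev's theorem gives a suitable pair $\{v,v^c\}$ at which the class is non-zero. The number of pairs needed is at most the dimension of the dual Selmer group for $Q=\emptyset$, and we may add further pairs to reach this number.
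\end{proof}

\section{Universal ordinary cohomology of $U(n,n)$}\label{sec:unitary}

\subsection{Levels and eigenvalues}
Let $\wt G$ be the quasi-split unitary group in $2n$ variables for $F/F^+$, and $P$ its Siegel parabolic. The lower right block identifies the Levi quotient of $P$ with $\GL(n)$ over $F$. Above each split place of $F^+$ we choose a place $v$ of $F$, one of the choices being $\fl$. This identifies the local group with $\GL_{2n}(F_v)$. We use the following tame level $\wt K$.
\begin{itemize}
\item At $\fl$: the Siegel parahoric, with coefficients in the character $\psi\circ\det$ of its lower right block.
\item At $v\mid\nn\nn^c$: the group $K_1(v^a)$, where $a={\rm ord}_v(\nn\nn^c)$.
\item At $v\in Q$: the subgroup of the Iwahori subgroup whose quotient is the $p$-part of $(k_v^\times)^{2n}$.
\item Elsewhere: a special maximal compact subgroup attached to the apartment of the diagonal torus, hyperspecial where $F/F^+$ is unramified.
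\end{itemize}

Fix an integer $m$ with $0\leq m\leq d$. For each of the $f$ chosen places $v\mid p$ fix a subset $J_v\subseteq\{1,\dots,2n\}$ of cardinality $n$, such that
\begin{equation}\label{eq:m}
\sum_{v}\#\{(i,j)\mid i\in J_v,\ j\notin J_v,\ i<j\}\;=\;m .
\end{equation}
This is possible because each summand can take every value from $0$ to $n^2$. For $v\in Q$ put $J_v=\{n+1,\dots,2n\}$. List $J_v$ as $i_1<\dots<i_n$ and its complement as $i'_1<\dots<i'_n$. We match the characters \eqref{eq:chi} for the two groups by
\begin{equation}\label{eq:recipe}
\wt\chi_{v,i_j}=\chi_{v,j}\,\psi,\qquad
\wt\chi_{v,i'_j}=(\chi_{v^c,n+1-j}\,\psi)^{-1}\epsilon^{1-2n},
\end{equation}
where $F_{v^c}$ is identified with $F_v$ by $c$. In particular this identifies the algebras $\Lambda[\Delta_Q]$ for the two groups.

We localize at the following eigenvalues. At $\mathcal V\setminus Q$ they are those of $\overline r$. At $p$ and $Q$ they are obtained from those of $C_Q$ by \eqref{eq:recipe}. The $2n$ residual characters at each such place are distinct, since $e$-parts separate the two blocks. Let $\wt C_Q$ be the resulting complex and $\wt C_{Q,\partial}$ its boundary version, and put
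$$
H_Q\;=\;H^d(\wt C_Q).
$$
These objects depend on $m$ and the $J_v$, which we omit from the notation.

\subsection{Shimura varieties}\label{sec:shimura}
Let $\mu$ be the cocharacter of the unitary similitude group given by $\diag(u\mathbf1_n,\mathbf1_n)$ or by $\diag(\mathbf1_n,u\mathbf1_n)$, whichever occurs in (P) below. This choice and the signs $\pm$ in this subsection depend on conventions for canonical models. Our arguments do not depend on them.

The group $\mu(\widehat\ZZ^\times)$ normalizes our levels and surjects onto $\widehat\ZZ^\times$ under the similitude character. So the locally symmetric space $\wt X$ of level $\wt K$ is the whole Shimura variety of level $\wt K\mu(\widehat\ZZ^\times)$. It has complex dimension $d$ and reflex field $\QQ$. Thus $G_\QQ$ acts on our complexes, commuting with the Hecke and diamond operators. We use three results on $\wt X$.

\begin{itemize}
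\item[(V)] (Caraiani--Scholze \cite{CS}, in the generality of \cite{Kos}.) Let $q$ split completely in $F$ and be prime to $p$ and the level. Localize at a mod $p$ eigensystem such that at no place above $q$ the ratio of two Satake parameters is $q$. Then $H^i(\wt X;k)=0$ for $i<d$ and $H^i_{\rm c}(\wt X;k)=0$ for $i>d$.

\item[(P)] (Pink \cite[Theorem 4.2.1]{Pink}.) The cohomology of the Borel--Serre stratum of $P$ with coefficients in $\OO/p^\alpha\OO$ is the sum of the stalks of the derived direct image at the zero-dimensional Baily--Borel strata. On it $G_\QQ$ acts through $\chi_{\rm cyc}$. An element $\sigma$ with $\chi_{\rm cyc}(\sigma)=u\in\ZZ_\ell^\times$ acts as left translation by $\mu(u)^{\pm1}$.

\item[(ES)] (Wedhorn \cite{Wed}; see also \cite{DHKZ}.) For $q$ as in the first sentence of (V), the Frobenius at $q$ satisfies the Hecke polynomial on $H^\bullet(\wt X;\QQ_p)$. The roots $\beta_I$ of this polynomial are indexed by the $f$-tuples $I=(I_v)$ of $n$-element subsets of $\{1,\dots,2n\}$. If $I'$ is the tuple of complements, then
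$$
\beta_I\beta_{I'}=q^dS_q^{\pm1},\qquad
\beta_I/\beta_{I'}=\prod_v\Big(\prod_{i\in I_v}\alpha_{v,i}\Big/\prod_{i\notin I_v}\alpha_{v,i}\Big).
$$
Here the $\alpha_{v,i}$ are the Satake parameters, and $S_q$ is the action of the scalar $q\in\QQ_q^\times$.
\end{itemize}

Let $\tau$ run through representatives for $G_{F^+}\backslash G_\QQ$, including $1$. For a representation $r$ of $G_F$ put $r^\tau(\sigma)=r(\tau\sigma\tau^{-1})$ for $\sigma\in G_{F'}$. Set
$$
z_\tau=\tau^{-1}z\tau,\qquad y=\prod_\tau z_\tau .
$$
If $r$ is unramified at the places above $\ell$ other than $\fl$ and $\fl^c$, then
\begin{equation}\label{eq:ztau}
r^\tau(z_\tau)=r(z),\qquad r^{\tau'}(z_\tau)=1\quad\text{for }\tau'\neq\tau .
\end{equation}

Theorem (V) applies to our eigensystem. Indeed, multiply the element $\sigma$ of (L2) by powers of the $z_\tau$ so that all $(\psi\psi^c)^\tau(\sigma)$ are non-trivial. A ratio of eigenvalues of $\overline r^\tau(\sigma)$ is then either $1$ or has non-trivial $e$-part, so it differs from $\overline\epsilon(\sigma)^{\pm1}$. Now choose $q$ by Chebotarev's theorem.

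It follows that $\wt C_Q$ is represented by free modules in degrees $\geq d$. Hence $H_Q$ is a submodule of a free $\Lambda$-module. It also follows that
\begin{equation}\label{eq:onto}
H_Q\to H^d(\wt C_{Q,\partial})\quad\text{is surjective.}
\end{equation}

\subsection{The boundary}

\begin{proposition}\label{prop:boundary}\
\begin{itemize}
\item[(a)] The cohomology of $\wt C_{Q,\partial}$ is $\Lambda$-torsion.
\item[(b)] $G_\QQ$ acts on it through an abelian quotient, $z^e$ acts trivially, and $z$ and $y$ have the same invariants.
\item[(c)] For every $i$ there is a surjection
$$
H^{i+d-m}(\wt C_{Q,\partial})^{z}\to H^i(C_Q),
$$
compatible with \eqref{eq:recipe}. For $v\in\mathcal V\setminus Q$, the Hecke polynomial of $\wt G$ at $v$ acts on the target as the product of the two polynomials which correspond to $\rho\psi$ and $(\rho\psi)^{c\vee}\epsilon^{1-2n}$, if the Hecke polynomials of $\GL(n)$ correspond to $\rho$.
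\item[(d)] For $Q=\emptyset$ the map in {\rm(c)} is bijective. This and {\rm(b)} also hold for the reductions of the complexes to $k$.
\end{itemize}
\end{proposition}

\begin{proof}
As $\overline r$ has two irreducible constituents of dimension $n$, only the stratum of $P$ contributes \cite[Theorem 2.4.2]{ACC}. At infinite level its cohomology is induced from that of $\GL(n)$ (\cite[\S5.4]{ACC}, \cite[\S4.1]{CN}). The eigensystems of $\GL(n)$ which survive localization have Galois representation $\rho_1$ or $\rho_2$.

Their cohomology in characteristic zero is cuspidal, so by Clozel's purity lemma it vanishes in non-pure weights. By Kostant's theorem, the boundary complex is therefore acyclic at all dominant weights outside finitely many proper affine subspaces. This proves (a).

Decompose the induced representation according to the double cosets of $P$ and $\wt K$ away from $p$. At $\fl$ these are represented by permutations $w_0=1,w_1,\dots,w_n$, where $w_j$ exchanges $j$ indices between the two blocks. For $u\in\ZZ_\ell^\times$ write
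$$
\mu(u)w_j=w_j\cdot\big(w_j^{-1}\mu(u)w_j\mu(u)^{-1}\big)\cdot\mu(u).
$$
The last factor lies in the level. The middle factor lies in the parahoric, and its lower right block has determinant $u^{\pm j}$. So by (P), $z$ and all its conjugates act on the $j$-th summand by $\zeta^{\pm j}$. This gives (b), and shows that the invariants form the summand $j=0$.

In this summand the level for $\GL(n)$ at $\fl$ and $\fl^c$ is maximal, with the character $\psi\circ\det$ at $\fl$. The central character of an eigensystem corresponds to the determinant of its Galois representation, up to a Tate twist. As $\det\rho_2$ is unramified at $\fl$, only $\rho_1$ occurs. Multiplication by $\psi\circ\det$ identifies this part with the $\rb$-part of the cohomology with no level at $\ell$.

At $v\mid\nn\nn^c$, the double cosets are the orbits of $P(\OO_{F_v})$ on primitive row vectors modulo $v^a$. They are indexed by the valuation $j\in\{0,\dots,a\}$ of the first half of the vector. The stabilizer projects onto $K_1(v^{a-j})\times K_1(v^j)$. The transpose of $K_1(v^{a-j})$ is conjugate to it, so we obtain exactly the components of $X$.

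At $Q$ we project to the trivial double coset. This is surjective, and it is equivariant for the dominant part of the torus up to the modulus character of $P$. That is \eqref{eq:recipe} for $J_v=\{n+1,\dots,2n\}$. At the remaining places away from $p$ there is one double coset. The formula for the Hecke polynomial is the Satake transform.

At $p$ we use the Bruhat filtration of the derived ordinary part of an induced representation \cite[\S5.3]{ACC}. Its graded pieces are indexed by all tuples $(J'_v)$ of $n$-element subsets. The piece for $(J'_v)$ is the nearly ordinary complex of $\GL(n)$, with degrees raised by the number of pairs $j<i$ with $j\notin J_v'$ and $i\in J'_v$. The torus acts on it through the corresponding shuffle, twisted by $\epsilon^{-1}$ composed with the roots given by these pairs. In terms of \eqref{eq:chi} this action is \eqref{eq:recipe} for $(J_v')$.

Suppose that this piece survives localization. By the central character, the product of the residual characters $\wt\chi_{v,i}$ for $i\in J'_v$ is $\det\rho_1|_{G_{F_v}}$. Comparing $e$-parts at $\Frob_v$ gives $J'_v=J_v$. So only one piece survives, and its shift is $d-m$. This holds for the coefficients $k$ and $\OO/p^\alpha\OO$ at level $K_{\alpha,\alpha}$, compatibly in $\alpha$. Passing to the limit proves (c) and (d).
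\end{proof}

\subsection{Classical points}
Let $\mathcal G_{2n}$ be the group of \cite[\S2.1]{CHT}. The symmetric pairing between $\rho_1$ and $\rho_2$ extends $\overline r$ to a homomorphism $G_{F^+}\to\mathcal G_{2n}(k)$ with multiplier $\epsilon^{1-2n}$. By an \emph{admissible lift} we mean a lift $r$ of this homomorphism, with the same multiplier, whose restriction to $G_F$ has the following properties. It is unramified outside $p\nn\nn^c\fl\fl^cQ$. The image of inertia at $\fl$ has order $e$. At each chosen $v\mid p$ it preserves a full flag whose graded characters lift the residual characters $\wt\chi_{v,1},\dots,\wt\chi_{v,2n}$. Put
$$
D=\binom{2n}{n}^f .
$$

\begin{proposition}\label{prop:classical}
Let $x$ be a classical weight outside the support of $\wt C_{Q,\partial}$. Then
$$
H_Q\otimes_{\Lambda,x}\overline\QQ_p\;=\;\bigoplus_\Pi H_\Pi,\qquad \dim H_\Pi\leq D,
$$
where $\Pi$ runs over finitely many regular algebraic conjugate self-dual cuspidal representations of $\GL(2n)$ over $F$. The Galois representation of $\Pi$ is conjugate to an admissible lift. The Hecke operators at $\mathcal V\setminus Q$ and the tori at $p$ and $Q$ act on $H_\Pi$ by the scalars which this lift prescribes.
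\end{proposition}

\begin{proof}
At $x$, cohomology with and without compact supports agree. By (V) both are concentrated in degree $d$. So the left side is classical interior cohomology, and it comes from the discrete spectrum.

By \cite[Theorem 2.5.2]{Mok}, a contributing representation $\pi$ has multiplicity one and lies in the packet of a global parameter. If this parameter were not a single cuspidal $\Pi$, then $\rho_1$ would be conjugate self-dual up to a Tate twist. This is impossible, as $\rho_1$ is ramified at $\fl$ and unramified at $\fl^c$. The representation $\Pi$ is tempered. Its Galois representation is pure and compatible with the local correspondence away from $p$ \cite{Car}. It is upper triangular at $p$, with the expected diagonal \cite{Ger}, and it has sign $+1$ \cite{BC2}.

We bound $\dim H_\Pi$ place by place. The archimedean packet consists of $D$ discrete series representations, and each contributes a line. At $p$ there is at most one nearly ordinary line. At $v\in Q$ the inducing character is regular, so the Jacquet module is multiplicity free and we get at most a line.

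At $\fl$, the theory of types \cite{Roche} shows that $\pi_\fl$ is induced from a spherical representation and the $\psi$-twist of another, and that it contains our character of the parahoric once. At $v\mid\nn\nn^c$ the conductor of $\pi_v$ is at least that of $\overline r$, hence at least $v^a$ by (iii). So there is at most a line of fixed vectors \cite{JPSS}.

At every other finite place $\pi_v$ is tempered and spherical, hence a constituent of a unitary unramified principal series. (See \cite[Chapter V]{Mac}; the exceptional case there does not occur for even unitary groups.) Its packet consists of the constituents of this principal series. So $\pi_v$ is the only spherical member, and $\Pi$ is unramified there. This proves $\dim H_\Pi\leq D$.

Finally, over a finite extension the Galois representation has a self-dual lattice \cite[Lemma 2.1.5]{CHT}. If the reduction is not split, its irreducible submodule is isotropic. Conjugate by $\diag(u\mathbf1_n,u^{-1}\mathbf1_n)$ in an adapted basis, with $u$ of small non-zero valuation in a ramified extension. This makes the reduction split and preserves self-duality. We obtain an admissible lift.
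\end{proof}

\begin{corollary}\label{cor:residual}
$\rb$ is of type $\emptyset$.
\end{corollary}

\begin{proof}
Choose $m$ with $H^m(C)\neq0$. Then $H_\emptyset\neq0$ by \eqref{eq:onto} and Proposition \ref{prop:boundary}. As $H_\emptyset$ is $\Lambda$-torsion free, an admissible lift exists. The graded characters of its residual flag at $v\mid p$ are distinct, so this flag is compatible with $\rho_1\oplus\rho_2$. It gives the required flags for $\rb$ at $v$ and $v^c$.
\end{proof}

\section{Galois representations}\label{sec:galois}

\subsection{A graded deformation ring}
The group $\Gm=\{\diag(u\mathbf1_n,u^{-1}\mathbf1_n)\}$ centralizes the image of $G_{F^+}$ in $\mathcal G_{2n}(k)$. It decomposes the $G_{F^+}$-module $\ad\overline r$ as
$$
\ad\overline r=A^-\oplus\Ind_F^{F^+}\ad\rb\oplus A^+,\qquad A^+=\Hom(\rho_2,\rho_1),\quad A^-=\Hom(\rho_1,\rho_2).
$$
We give these summands the degrees $-1,0,1$. The modules $A^+$ and $A^-$ are dual to each other.

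For $v\mid p$ let $A_v^\pm\subseteq A^\pm$ consist of the maps preserving the flag. Define $\Sel(A^\pm)\subseteq H^1(F^+,A^\pm)$ by the condition $H^1(F_v,A_v^\pm)$ at $p$ and the unramified condition elsewhere. Define $\Sel(A^\mp(1))$ by the orthogonal conditions. At good places and at $\nn\nn^c$ the local cohomology of $A^\pm$ vanishes, as one sees from $e$-parts. It also vanishes at $\fl$, because of $z$.

For the same reason, no subquotient of $A^\pm$ has local $H^0$ or $H^2$ at $p$. A complex conjugation fixes an orthogonal Lie algebra in $\ad\overline r$, which meets $A^\pm$ in dimension $n(n-1)/2$. So \eqref{eq:m} and the Greenberg--Wiles formula give
\begin{equation}\label{eq:euler}
\dim\Sel(A^\pm)-\dim\Sel(A^\mp(1))=\delta^\pm,\qquad \delta^+=m-q_0,\quad \delta^-=q_0+l_0+1-m .
\end{equation}

\begin{lemma}\label{lem:span}
Choose finitely many linearly independent classes in $H^1(F^+,A)$ for each of the modules $A=A^+,A^-,A^+(1),A^-(1)$. Then their joint values on $G_L$ span the direct sum of the corresponding copies of these modules over $k$.
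\end{lemma}

\begin{proof}
The element $z$ is central in $\Gal(L/F')$ and acts on $A$ by $\zeta^{\pm1}$. So this group has no cohomology in $A$, and restriction from $G_{F^+}$ to $G_L$ is injective on $H^1$. By (L1) the four modules are absolutely irreducible on $G_{F'(\zeta_p)}$. They are pairwise non-isomorphic on $G_{F'}$, by Schur's lemma and the action of $z$. The span is a $G_{F'}$-submodule. If it were proper, a non-trivial linear combination of the classes for a single $A$ would vanish on $G_L$.
\end{proof}

Consider the universal ring for admissible lifts. Conjugation by $\Gm$ grades it, in the completed sense. We first impose the homogeneous condition $r(z)=\diag(\zeta\mathbf1_n,\mathbf1_n)$. We then divide by $2n^2-1$ elements of degree $0$ whose differentials form a basis of the dual of the space of coboundaries of $\Ind\ad\rb$. Call the resulting graded ring $\mathcal R_Q$. By Hensel's lemma, every admissible lift is conjugate to a point of $\mathcal R_Q$.

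The tangent space of $\mathcal R_Q$ is the sum of $\Sel(A^-)$, the tangent space of $R_Q$, and $\Sel(A^+)$. Let $s^-,s,s^+$ be their dimensions. We get a minimal graded presentation
\begin{equation}\label{eq:presentation}
\OO[[X_1,\dots,X_s,\,Y^+_1,\dots,Y^+_{s^+},\,Y^-_1,\dots,Y^-_{s^-}]]\to\mathcal R_Q .
\end{equation}
Let $\wt R_Q$ be the part of degree $0$ and $B^\pm$ the part of degree $\pm1$. Then $\wt R_Q$ is topologically generated by the $X_i$ and the $Y_i^+Y_j^-$, and $B^\pm=\sum_i\wt R_QY_i^\pm$. Put $\fI=B^+B^-$, and let $\wt\mm$ be the maximal ideal of $\wt R_Q$. On $G_F$ write the lift over $\mathcal R_Q$ as
$$
r=\begin{pmatrix}a&b^+\\ b^-&a'\end{pmatrix}.
$$
The entries of $a$ and $a'$ lie in $\wt R_Q$, and those of $b^\pm$ lie in $B^\pm$. The characters at $p$ and $Q$ are invariant under conjugation, so they have values in $\wt R_Q$.

\begin{lemma}\label{lem:traces}\
\begin{itemize}
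\item[(a)] $a\psi^{-1}$ modulo $\fI$ is a deformation of type $Q$, and it defines a surjection $R_Q\to\wt R_Q/\fI$.
\item[(b)] The elements $\tr(b^+(\sigma)b^-(\sigma'))$ with $\sigma,\sigma'\in G_L$ span $\fI/\wt\mm\fI$ over $k$.
\item[(c)] $\wt R_Q$ is topologically generated by the traces of $r|_{G_F}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\wt R_Q/\fI=\mathcal R_Q/(B^+,B^-)$. Over this ring $r$ is block diagonal, and its unique flags respect the blocks. The map in (a) is bijective on tangent spaces by Shapiro's lemma. Modulo $\wt\mm B^\pm$ we have $b^\pm(\sigma)=\sum_i x_i^\pm(\sigma)Y_i^\pm$ for $\sigma\in G_L$, where the $x_i^\pm$ form a basis of $\Sel(A^\pm)$. So (b) follows from Lemma \ref{lem:span}.

The projectors onto the two blocks are polynomials in $r(z)$ over $\OO$. Hence $\tr a(\sigma)$ and the elements in (b) are linear combinations of traces of $r$. Since $R_Q$ is generated by traces, (a) and (b) imply (c).
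\end{proof}

\subsection{The Galois action on cohomology}
Assume $H_Q\neq0$. Let $\mathbf T_Q\subseteq\End_\Lambda(H_Q)$ be the algebra generated by $\Lambda[\Delta_Q]$, the torus at $p$, and the Hecke operators at $\mathcal V\setminus Q$. It is finite and torsion free over $\Lambda$.

The finite order characters outside the support of the boundary are Zariski dense in $\Spec\Lambda$. So $H_Q$ embeds into the product of its specializations at these characters. By Proposition \ref{prop:classical}, $\mathbf T_Q$ is therefore a closed subring of a product of $p$-adic fields, and in particular it is reduced. The admissible lifts map $\wt R_Q$ to the same product. By Lemma \ref{lem:traces}(c) and Chebotarev's theorem we obtain a surjection
$$
\wt R_Q\to\mathbf T_Q .
$$

Let $\fq$ be a minimal prime of $\mathbf T_Q$. It lies over $(0)\subseteq\Lambda$. As $\wt R_Q$ is a direct summand of $\mathcal R_Q$, some prime of $\mathcal R_Q$ lies over $\fq$. Let $\Omega$ be an algebraic closure of its residue field, and let $r$ now denote the lift over $\Omega$.

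\begin{lemma}\label{lem:monodromy}
The image of $G_{F'}$ under $(r^\tau)_\tau$ is Zariski dense in $\GL_{2n}^f$.
\end{lemma}

\begin{proof}
We first show that $r$ is irreducible. The component $\Spec\mathbf T_Q/\fq$ has a point over every classical weight. Choose a weight outside the support of the boundary, such that the Hodge--Tate weights at an embedding cannot be divided into two halves with equal sums. Suppose that $r$ is reducible. Then the Galois representation at such a point is $r_1\oplus r_2$, with $r_i$ lifting $\rho_i$ and $r_1^c\cong r_2^\vee\epsilon^{1-2n}$. The algebraic character $\det r_1$ is pure of weight $n(2n-1)$. So the Hodge--Tate weights of $r_1$ and $r_2$ have equal sums, a contradiction.

Since $p$ splits completely, inertia at one place of $F'$ above $p$ acts through triangular matrices whose $2fn$ diagonal characters are the independent universal characters of $\Lambda$, up to inversion and twist. So the Zariski closure contains a maximal torus. It therefore suffices to show that the identity component of the closure of $r(G_F)$ is $\GL_{2n}$.

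This component is reductive of full rank, hence a product of general linear groups, whose blocks are permuted transitively by $G_F$. If there is more than one block, then $r=\Ind r'$ from a proper subgroup. The elements conjugate to $z$ fix all blocks, because $e>2n$. Reduce modulo a valuation ring of $\Omega$ dominating the image of $\mathcal R_Q$. If $\overline r'$ is reducible, then $\rho_1$ is induced, contrary to (L1). If it is irreducible, it is a constituent of the restriction of one $\rho_i$. Then $z$ acts on $\overline r$ by a scalar, which is false.
\end{proof}

Put $V=\bigotimes_\tau\bigwedge^nr^\tau$. This is a representation of $G_{F'}$ of dimension $D$.

\begin{proposition}\label{prop:galois}
There is a character $\nu$ of $G_{F'}$ such that $H_Q\otimes_{\mathbf T_Q}\Omega\cong\nu\otimes V$. The value $\nu(z_\tau)$ is independent of $\tau$, and it is either $1$ or $\zeta^{-n}$.
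\end{proposition}

\begin{proof}
Put $W=H_Q\otimes_{\mathbf T_Q}\Omega$. By semicontinuity, Proposition \ref{prop:classical} and strong multiplicity one for $\GL(2n)$, we have $0<\dim W\leq D$.

Let $\langle u\rangle$ denote the action of a scalar $u\in\widehat\ZZ^\times$. It is the diamond operator of $u\mu(u)^{-2}=\diag(u^{-1}\mathbf1_n,u\mathbf1_n)^{\pm1}$. It lies in $\mathbf T_Q$, since at $\nn\nn^c$ it acts through the central character, that is, through $\det r$. Rational scalars act trivially, so $S_q=\langle\chi_{\rm cyc}(\Frob_q)\rangle^{\pm1}$. Thus there is a character $\eta=\epsilon^{-d}\langle\chi_{\rm cyc}\rangle^{\pm1}$ of $G_\QQ$ whose value at $\Frob_q$ is $\beta_I\beta_{I'}$. From the level at $\fl$ we get $\eta(z_0)=\psi(z_0)^{\pm n}$.

Now apply (ES) at the finite order weights, and use Chebotarev's theorem. For every $\sigma\in G_{F'}$ we find that $\sigma^2$, acting on $W$, satisfies the characteristic polynomial of
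\begin{equation}\label{eq:ES}
\eta(\sigma)\cdot\prod_\tau\det r^\tau(\sigma)^{-1}\cdot V(\sigma^2).
\end{equation}

Let $\mathbf G$ be the Zariski closure of the image of $G_{F'}$ in $\GL_{2n}^f\times\Gm\times\GL(W^{\rm ss})$ under $((r^\tau),\eta,W^{\rm ss})$. It is reductive, and the relation \eqref{eq:ES} holds on it. The kernel of its projection to the first two factors is reductive and consists of elements with unipotent square, so it is finite. By Lemma \ref{lem:monodromy}, the derived group $\mathbf G'$ of $\mathbf G^0$ is therefore $\SL_{2n}^f$.

By \eqref{eq:ES}, every weight of $\mathbf G'$ on $W^{\rm ss}$ is a weight of $V$. The weights of $V$ form one Weyl orbit of cardinality $D$. As $0<\dim W\leq D$, we get $W^{\rm ss}\cong V$ on $\mathbf G'$. Hence $W$ is irreducible, and $W\cong\nu\otimes V$ by Schur's lemma.

Every element of $\mathbf G$ can be multiplied by an element of $\mathbf G'$ so that its image in $\GL_{2n}^f$ is central. Then \eqref{eq:ES} gives $\nu^2=\eta\prod_\tau(\det r^\tau)^{-1}$. Evaluating at $\tau^{-1}z_0\tau$ yields $\nu(z_\tau)=\psi(z_0)^{\pm n-n}$.
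\end{proof}

\begin{corollary}\label{cor:rankone}
The elements $z^e$ and $y^e$ act trivially on $H_Q$.
\begin{itemize}
\item[(a)] $M_Q:=H_Q^{\,y}$ has rank one at every minimal prime of $\mathbf T_Q$.
\item[(b)] Let $\mathrm{pr}$ be the projector onto $H_Q^{\,z}$, and let $\Gamma$ be the group generated by the commutators $[\sigma,z]$ for $\sigma\in G_{F'}$. For one of the blocks $a_*\in\{a,a'\}$ we have
$$
\mathrm{pr}\circ\gamma\circ\mathrm{pr}=\det a_*(\gamma)\cdot\mathrm{pr}\qquad\text{for all }\gamma\in\Gamma .
$$
\end{itemize}
\end{corollary}

\begin{proof}
The module $H_Q$ embeds into the sum of its generic fibres, so we may compute in $\nu\otimes V$. The eigenvalues of $z$ on $\bigwedge^nr$ are $1,\zeta,\dots,\zeta^n$. The two extreme eigenspaces are the top exterior powers of the two blocks. By Proposition \ref{prop:galois} and \eqref{eq:ztau}, the invariants of $z_\tau$ are obtained by taking one of these two lines in the factor $\tau$. The choice of line depends only on the sign in $\eta$. The eigenvalues of $y$ are $\zeta^{\pm\sum j_\tau}$ with $0\leq j_\tau\leq n$, and $e>fn$. This gives (a). On $\Gamma$, the character $\nu$ and the $r^\tau$ with $\tau\neq1$ are trivial. This gives (b).
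\end{proof}

\subsection{Local-global compatibility}

\begin{theorem}\label{thm:lgc}
The ring $R_Q$ acts on $H^\bullet(C_Q)$ by Hecke operators. The action is compatible with the characters \eqref{eq:chi}, with $\Lambda[\Delta_Q]$, and with the Hecke polynomials at the good places outside $Q$. For each $m$ there is a surjection $M_Q\to H^m(C_Q)$, and $\wt R_Q$ and $R_Q$ act on its target through their common quotient $\wt R_Q/\fI$.
\end{theorem}

\begin{proof}
Let $H^m(C_Q)\neq0$. By \eqref{eq:onto} and Proposition \ref{prop:boundary}, both $H_Q^{\,z}$ and $M_Q$ surject onto it, so $\wt R_Q$ acts on it. Let $\fa$ be its annihilator. We show that $\fI\subseteq\fa$.

Commutators act trivially on the boundary. So Corollary \ref{cor:rankone}(b) gives $\det a_*(\gamma)\equiv1\pmod\fa$ for $\gamma\in\Gamma$. Suppose that $a_*=a$; the other case is symmetric. For $\sigma,\sigma'\in G_L$ put $\gamma=[\sigma,z]$ and $\gamma'=[\sigma',z]$. These lie in $G_L$, and
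$$
\det a(\gamma\gamma')\equiv\det a(\gamma)\det a(\gamma')+\tr\big(b^+(\gamma)b^-(\gamma')\big)\pmod{\wt\mm\fI}.
$$
Modulo $\wt\mm\fI$, the last term is $(1-\zeta)(1-\zeta^{-1})\tr(b^+(\sigma)b^-(\sigma'))$. By Lemma \ref{lem:traces}(b) we get $\fI\subseteq\fa+\wt\mm\fI$. Nakayama's lemma gives $\fI\subseteq\fa$.

So $R_Q$ acts, by Lemma \ref{lem:traces}(a). Compatibility at $p$ and $Q$ follows from \eqref{eq:recipe}. At a good place $v$, the characteristic polynomial of $r(\Frob_v)$ has two factorizations over the local Hecke algebra of $H^m(C_Q)$. One comes from $a\oplus a'$, the other from Proposition \ref{prop:boundary}(c). They lift the same coprime factorization, so they agree. Finally, $R_Q$ is topologically generated by the traces at good places. Hence the actions in the various degrees combine to a map into the Hecke algebra of $H^\bullet(C_Q)$.
\end{proof}

\section{Selmer groups of twists}\label{sec:selmer}

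Let $\kappa$ be a character of $G_{F^+}$ with values in $k[t]/t^{p^N}$ and $\kappa\equiv1\pmod t$. Suppose that it is unramified outside a Taylor--Wiles set $Q$, and trivial on the decomposition groups at $p\ell\nn\nn^c$. Put
$$
A_\kappa^\pm=A^\pm\otimes_k(k[t]/t^2)(\kappa^{\pm2}).
$$
Define $\Sel(A_\kappa^\pm)$ by the same local conditions as before. At $Q$ all local cohomology vanishes.

\begin{proposition}\label{prop:twist}
For every $N$ there are a Taylor--Wiles set $Q_N$ of level $N$ and a character $\kappa_N$ as above, with the following properties. The cardinality of $Q_N$ is independent of $N$, the conclusion of Lemma \ref{lem:TW} holds for $Q_N$, and for both signs
$$
\dim{\rm im}\big(\Sel(A^\pm_{\kappa_N})\to\Sel(A^\pm)\big)\;\leq\;\max(\delta^\pm,0).
$$
\end{proposition}

\begin{proof}
By (L3), fix $\sigma_0\in G_{F(\zeta_{p^\infty})}$ such that $\rb(\sigma_0)$ and $\rb^c(\sigma_0)$ each have distinct eigenvalues and $\psi\psi^c(\sigma_0)\neq1$. Then $\sigma_0-1$ is invertible on $A^\pm$ and $A^\pm(1)$. We represent each class by the unique cocycle which vanishes at $\sigma_0$.

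Let $x\in\Sel(A^\pm)$ and $x'\in\Sel(A^\mp(1))$. The class of $x\cup x'$ in $H^2(F^+,k(1))$ is locally trivial, hence trivial. Choose cochains $\omega=\omega_{x,x'}$, bilinear in $x$ and $x'$, with coboundary $x\cup x'$. For $g,h\in G_L$ the cochain relation gives
\begin{equation}\label{eq:heisenberg}
\omega(\sigma_0[g,h])-\omega(\sigma_0)=\omega([g,h])=\langle x(h),x'(g)\rangle-\langle x(g),x'(h)\rangle .
\end{equation}
By Lemma \ref{lem:span}, the right sides span all pairs of bilinear forms on $\Sel(A^+)\times\Sel(A^-(1))$ and on $\Sel(A^-)\times\Sel(A^+(1))$. So there are finitely many commutators $\gamma_j$ of elements of $G_L$, and scalars $u_j\in k$, such that
$$
\beta(x,x')=\sum_ju_j\,\omega_{x,x'}(\gamma_j)
$$
has maximal rank for both signs. By \eqref{eq:euler}, its left kernel has dimension $\max(\delta^\pm,0)$. These choices do not depend on $N$.

Let $S$ be a finite set of places of $F^+$ which contains those below $p\ell\nn\nn^c\infty$, generates the class group, and is such that all our modules and cochains factor through $G_{F^+,S}$. Let $E_S$ be the group of $S$-units. Choose distinct primes $\fq_j,\fq_j'\notin S$ of $F^+$ with Frobenius elements $\sigma_0\gamma_j$ and $\sigma_0$ in a sufficiently large finite quotient of $G_{F^+,S}$. The places above them form a Taylor--Wiles set of level $N$.

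The commutator $\gamma_j$ is trivial on $F^+(\zeta_{p^N},E_S^{1/p^N})$. So the $p^N$-th power residue symbols at $\fq_j$ and $\fq_j'$ agree on $E_S$. By class field theory their quotient extends to a character $\phi_j:G_{F^+}\to\mu_{p^N}\cong\ZZ/p^N$, which is ramified only at $\fq_j,\fq_j'$ and is locally trivial at $S$. Put
$$
\kappa_N=\prod_j(1+u_jt)^{\phi_j},
$$
and enlarge the set of primes to $Q_N$ by Lemma \ref{lem:TW}.

Suppose that $x$ lifts to $\Sel(A^\pm_{\kappa_N})$, say to the cocycle $x+tx_1$. Then $x_1$ has coboundary $-\phi\cup x$, where $\phi=\pm2\sum_ju_j\phi_j$. Therefore
$$
x_1\cup x'-\phi\cup\omega_{x,x'}
$$
is a $2$-cocycle with values in $k(1)$, and its local invariants have sum zero.

At $S$ we have $\phi=0$, and $x_1$ is a local cocycle satisfying the Selmer condition. So the invariant is zero. Outside $S$ and the $\fq_j,\fq_j'$ the $2$-cocycle is unramified. On the chosen decomposition groups at $\fq_j$ and $\fq_j'$, the cocycles $x$ and $x'$ vanish identically, and $\omega$ is an unramified homomorphism. By the formula for the tame symbol, the two invariants are $u_j\omega(\sigma_0\gamma_j)$ and $-u_j\omega(\sigma_0)$, up to a non-zero factor independent of $j$. By \eqref{eq:heisenberg} we obtain $\beta(x,x')=0$ for all $x'$.
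\end{proof}

\section{Patching}\label{sec:patching}

Let $m_0$ be the largest degree in which $C$ has cohomology. By Nakayama's lemma and \eqref{eq:control}, it is also the largest such degree for $C\otimes^{\mathbf L}_\Lambda k$ and for every $C_Q$. From now on we take $m=m_0$, and we choose $Q_N$ and $\kappa_N$ as in Proposition \ref{prop:twist}.

Let $\Lambda_\infty$ be a power series ring in $n|Q_N|$ variables over $\Lambda$, and let $\fa_\infty$ be the ideal they generate. Fix the usual surjections $\Lambda_\infty\to\Lambda[\Delta_{Q_N}]$. Their kernels tend to zero. Put $\mathcal P=\OO[[X_1,\dots,X_s]]$. By Lemma \ref{lem:TW},
\begin{equation}\label{eq:dim}
\dim\Lambda_\infty=\dim\mathcal P+l_0 .
\end{equation}

\subsection{Cyclicity}

\begin{lemma}\label{lem:free}
$M_Q$ is free over $\Lambda[\Delta_Q]$, and its module of $\Delta_Q$-coinvariants is $M_\emptyset$.
\end{lemma}

\begin{proof}
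Let $\wt C_Q'$ be the direct summand of $\wt C_Q$ on which $y-1$ is topologically nilpotent. Then $H^d(\wt C'_Q)=M_Q$. By the analogue of \eqref{eq:control} for $\wt G$, it suffices to show that $\wt C'_\emptyset\otimes^{\mathbf L}_\Lambda k$ is concentrated in degree $d$. By (V) it has no cohomology in lower degrees, and in degree $i>d$ its cohomology agrees with that of the boundary. By Proposition \ref{prop:boundary}(d) the latter is $H^{i-d+m_0}(C\otimes^{\mathbf L}_\Lambda k)=0$.
\end{proof}

\begin{theorem}\label{thm:cyclic}
We have $m_0\leq q_0+l_0$. If equality holds, then $H^{m_0}(C)$ is a cyclic $R$-module.
\end{theorem}

\begin{proof}
Put $\overline H=H^{m_0}(C)\otimes_Rk\neq0$ and $k_N=k[t]/t^{p^N}$.

\emph{Step 1: twisting.} View $k_N$ as a $\Lambda[\Delta_{Q_N}]$-algebra through $\kappa_N\circ\det$. Multiplication by the locally constant function $\kappa_N\circ\det$ identifies $C_{Q_N}\otimes^{\mathbf L}k_N$ with $(C\otimes^{\mathbf L}_\Lambda k)\otimes_kk_N$, and twists the Hecke operators by $\kappa_N$. Top degree cohomology commutes with base change. So Theorem \ref{thm:lgc} gives a surjection
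\begin{equation}\label{eq:twisted}
M_{Q_N}\otimes_{\wt R_{Q_N},\,\xi_N}k_N\to\overline H\otimes_kk_N .
\end{equation}
Here $\xi_N:\wt R_{Q_N}/\fI\to k_N$ is the point which induces the deformation $\rb\kappa_N$ on $R_{Q_N}$, as one checks on the traces at good places.

\emph{Step 2: relations.} By Shapiro's lemma, the lift at $\xi_N$ is conjugate modulo $t^2$ to $\overline r\cdot\diag(\kappa_N\mathbf1_n,\kappa_N^{-1}\mathbf1_n)$. Let $\varphi:B^\pm\to k[t]/t^2$ be linear over $\xi_N$. Define a ring homomorphism from $\mathcal R_{Q_N}$ to the dual numbers over $k[t]/t^2$ by $\xi_N$ in degree $0$, by $\varphi$ times the dual number in degree $\pm1$, and by zero in all other degrees. The resulting lift gives a class in $\Sel(A^\pm_{\kappa_N})$. Its image in $\Sel(A^\pm)$ has coordinates $\varphi(Y_i^\pm)\bmod t$. By Proposition \ref{prop:twist}, these vectors lie in a space of dimension $\max(\delta^\pm,0)$.

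The $Y_i^\pm$ generate $B^\pm$ minimally. So there are $s^\pm-\max(\delta^\pm,0)$ relations
\begin{equation}\label{eq:relations}
\sum_ig^\pm_{ji}\,Y_i^\pm=0,\qquad g^\pm_{ji}\in\wt\mm,
\end{equation}
such that the matrix $(\xi_N(g_{ji}^\pm))$ is, modulo $t^2$, equal to $t$ times a matrix over $k$ with independent rows.

\emph{Step 3: the limit.} Let $\mathcal S$ be the part of degree $0$ of the power series ring in \eqref{eq:presentation}. It does not depend on $N$, and its quotient by the $Y_i^+Y_j^-$ is $\mathcal P$. Choose bases of the $M_{Q_N}$ which lift a fixed basis of $M_\emptyset$. Lift the matrices of the generators of $\mathcal S$ to $\Lambda_\infty$, the structure maps to $\Lambda_\infty\to\mathcal S$, the $g_{ji}^\pm$ to $\mathcal S$, and $\xi_N$ and \eqref{eq:twisted} to $k[[t]]$. All these data lie in compact sets, so they converge along a subsequence.

We obtain a finite free $\Lambda_\infty$-module $M_\infty$ with an action of $\mathcal S$, through which the action of $\Lambda_\infty$ factors. We have $M_\infty/\fa_\infty=M_\emptyset$, and $\mathcal S$ has the same image in $\End(M_\emptyset)$ as $\mathbf T_\emptyset$. We also obtain $\xi:\mathcal P\to k[[t]]$ and a surjection
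\begin{equation}\label{eq:limit}
M_\infty\otimes_{\mathcal S,\xi}k[[t]]\to\overline H\otimes_kk[[t]] .
\end{equation}
The limits of the relations \eqref{eq:relations}, multiplied by any $Y_l^\mp$, annihilate $M_\infty$.

\emph{Step 4: regularity.} Let $R_\infty$ be the image of $\mathcal S$ in $\End(M_\infty)$. Let $\fp=\ker\xi$, and let $h$ be its height in $\mathcal P$. By \eqref{eq:limit}, $M_{\infty,\fp}\neq0$. The module $M_\infty$ is Cohen--Macaulay of dimension $\dim\Lambda_\infty$. By \eqref{eq:dim}, $M_{\infty,\fp}$ is therefore Cohen--Macaulay of dimension $h+l_0$.

For each sign, some maximal minor of the matrix $(g_{ji}^\pm)$ is not in $\fp$. So the ideal of $R_{\infty,\fp}$ generated by the $Y_i^+Y_j^-$ needs only $\max(\delta^+,0)\max(\delta^-,0)$ generators. The ring $\mathcal P_\fp$ is regular. Hence
$$
h+l_0\;=\;\dim R_{\infty,\fp}\;\leq\;{\rm embdim}\,R_{\infty,\fp}\;\leq\;h+\max(\delta^+,0)\max(\delta^-,0).
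$$
As $l_0>0$, we get $\delta^->0$. By \eqref{eq:euler} this says that $m_0\leq q_0+l_0$.

If equality holds, then $\delta^+=l_0$ and $\delta^-=1$. So $R_{\infty,\fp}$ is regular, and $M_{\infty,\fp}$ is free over it by the Auslander--Buchsbaum formula.

\emph{Step 5: the rank.} The component of $\Spec R_\infty$ through $\fp$ is finite and surjective over $\Spec\Lambda_\infty$. So it contains a prime lying over $\fa_\infty$. The fibre of $M_\infty$ at this prime is the fibre of $M_\emptyset$ at a minimal prime of $\mathbf T_\emptyset$. It has dimension one by Corollary \ref{cor:rankone}(a). By semicontinuity $M_{\infty,\fp}$ has rank one, and \eqref{eq:limit} gives $\dim_k\overline H=1$.
\end{proof}

\subsection{Freeness}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The first assertion is Corollary \ref{cor:residual}. Apply Theorem \ref{thm:cyclic} to $\mm$ and to $\mm^\vee$. By Poincar\'e duality, $C\otimes_\Lambda^{\mathbf L}k$ has cohomology only in the degrees $q_0,\dots,q_0+l_0$. We now run the argument of Calegari and Geraghty for the summands $C_{Q_N,\mm}$ of $C_{Q_N}$ which lie over $C_\mm$. They are represented by minimal complexes in these degrees.

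Choose surjections $\mathcal P\to R_{Q_N}$, and lift the structure maps to $\iota_N:\Lambda_\infty\to\mathcal P$. By Theorem \ref{thm:lgc} the $X_i$ act on cohomology by Hecke operators. Lifting these to the derived Hecke algebra gives an action of $\mathcal P$ on $C_{Q_N,\mm}$ in the derived category. For $\lambda\in\Lambda_\infty$, the operator $\lambda-\iota_N(\lambda)$ kills cohomology, so its $d$-th power is null-homotopic.

Pass to a limit as in Step 3 (cf.\ \cite[\S3]{KT}, \cite[\S6.4]{ACC}). We obtain a minimal complex $C_\infty$ over $\Lambda_\infty$ in the same degrees, with $C_\infty/\fa_\infty\cong C_\mm$ and with an action of $\mathcal P$. We also obtain $\iota:\Lambda_\infty\to\mathcal P$ and a surjection $\mathcal P/\iota(\fa_\infty)\to R$ compatible with the action on $\HH_\mm^{q_0+l_0}$. On $H^\bullet(C_\infty)$ we have $(\lambda-\iota(\lambda))^d=0$. On $H_\infty=H^{q_0+l_0}(C_\infty)$ we have $\lambda=\iota(\lambda)$, because top degree cohomology commutes with base change.

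Thus $H^\bullet(C_\infty)$ is non-zero and finite over $\mathcal P$. By \eqref{eq:dim} it has codimension at least $l_0$ over $\Lambda_\infty$. By \cite[Lemma 6.2]{CG}, such a complex of length $l_0$ is a resolution of its top degree cohomology. So $H_\infty$ is non-zero, of projective dimension $l_0$ over $\Lambda_\infty$, and of depth $\dim\mathcal P$. Hence it is free over $\mathcal P$.

It follows that $\HH_\mm^{q_0+l_0}=H_\infty/\fa_\infty$ is non-zero and free over $\mathcal P/\iota(\fa_\infty)$. This ring acts through its quotient $R$, so it equals $R$. In particular $m_0=q_0+l_0$. By Theorem \ref{thm:cyclic}, the direct summand $\HH^{q_0+l_0}_\mm$ of $H^{m_0}(C)$ is cyclic. So it is free of rank one. Every Hecke operator commutes with $R$ and therefore lies in $R$. This gives $R\cong\mathbf h_\mm^{q_0+l_0}$.

Finally, let $v$ be any place as in (a). Repeat the construction with $v,v^c\in S_0$ and a different $\ell$, so that $v$ is good. The two isomorphisms agree on the traces at places which are good for both choices, and these traces generate $R$. So the isomorphisms are equal, and compatibility holds at $v$.
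\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Top degree cohomology commutes with base change, so (b) follows from Theorem \ref{thm:A} and Hida theory. For the same reason $H^{q_0+l_0}_{\rm ord}(X(K_{1,1});k)_{\mm^\vee}$ is non-zero and cyclic, and Poincar\'e duality gives (a). By (b), a point as in (c) gives an eigenclass in characteristic zero. It is cuspidal by section \ref{sec:hida}.
\end{proof}

\section{$p$-adic $L$-functions}\label{sec:L}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Since $F$ is totally imaginary, the component groups at infinity which appear in \cite{Jan} are trivial. The locally symmetric space for $\GL(n+1)\times\GL(n)$ is a product. So its complex at $\mm^\vee$ is the completed tensor product of the complexes at $\mm_{n+1}^\vee$ and $\mm_n^\vee$.

Theorem \ref{thm:A} applies to each factor of rank at least two. For $\GL(1)$ the space is a union of tori of dimension $f-1$. The limit of their top degree cohomology under transfer is free of rank one over the completed group ring of the ray class group of level $p^\infty$. By class field theory, the localization of this ring is the deformation ring.

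Each of the two complexes vanishes above its own degree $q_0+l_0$. By right exactness, $\HH^{q_0+l_0}_{\mm^\vee}$ is the completed tensor product of their top degree cohomology modules. So it is free of rank one over $R_{n+1}\widehat\otimes_\OO R_n$, which is therefore the Hecke algebra.

Choose a generator of this module. Let $L_p$ be the coordinate of the class $L_p^{0,0}$ of \cite[\S5]{Jan} with respect to it. It is well defined up to a unit. Its interpolation property is \cite[Theorem 6.7]{Jan}. The hypotheses of that theorem are that $p\nmid n(n+1)$, that $\mm$ is non-Eisenstein, and that the freeness conjecture holds for $\mm$. All three are now satisfied.
\end{proof}

\begin{thebibliography}{AHTW}\small

\bibitem[ACC]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung, J.~Newton, P.~Scholze, R.~Taylor, J.~Thorne, \emph{Potential automorphy over CM fields}, Ann.\ of Math.\ 197 (2023).

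\bibitem[AHTW]{AHTW} L.~A'Campo, B.~Hevesi, J.~Thorne, D.~Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.

\bibitem[BC1]{BC1} J.~Bella\"iche, G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[BC2]{BC2} J.~Bella\"iche, G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos.\ Math.\ 147 (2011).

\bibitem[Car]{Car} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math.\ J.\ 161 (2012).

\bibitem[CG]{CG} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent.\ Math.\ 211 (2018).

\bibitem[CGH]{CGH} A.~Caraiani, D.~Gulotta, C.-Y.~Hsu, C.~Johansson, L.~Mocz, E.~Reinecke, S.-C.~Shih, \emph{Shimura varieties at level $\Gamma_1(p^\infty)$ and Galois representations}, Compos.\ Math.\ 156 (2020).

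\bibitem[CHT]{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ.\ Math.\ IH\'ES 108 (2008).

\bibitem[CN]{CN} A.~Caraiani, J.~Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

\bibitem[CS]{CS} A.~Caraiani, P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann.\ of Math.\ 199 (2024).

\bibitem[DHKZ]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[Ger]{Ger} D.~Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math.\ Ann.\ 373 (2019).

\bibitem[Gho]{Gho} S.~Gholami, \emph{Non-Eisenstein cohomology of locally symmetric spaces for $GL_2$ over a CM field}, arXiv:2203.13747.

\bibitem[Hid]{Hida} H.~Hida, \emph{Automorphic induction and Leopoldt type conjectures for $GL(n)$}, Asian J.\ Math.\ 2 (1998).

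\bibitem[HP]{HP} G.~Harder, R.~Pink, \emph{Modular konstruierte unverzweigte abelsche $p$-Erweiterungen von $\QQ(\zeta_p)$ und die Struktur ihrer Galoisgruppen}, Math.\ Nachr.\ 159 (1992).

\bibitem[HT]{HT} D.~Hansen, J.~Thorne, \emph{On the $GL_n$-eigenvariety and a conjecture of Venkatesh}, Selecta Math.\ 23 (2017).

\bibitem[IKM]{IKM} S.~Iyengar, C.~Khare, J.~Manning, \emph{Freeness of Hecke modules at non-minimal levels}, arXiv:2208.13097.

\bibitem[Jan]{Jan} F.~Januszewski, \emph{Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values}, Amer.\ J.\ Math.\ 146 (2024).

\bibitem[JPSS]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro, J.~Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math.\ Ann.\ 256 (1981).

\bibitem[Kos]{Kos} T.~Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.

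\bibitem[KT]{KT} C.~Khare, J.~Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer.\ J.\ Math.\ 139 (2017).

\bibitem[Mac]{Mac} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem[Mok]{Mok} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem.\ Amer.\ Math.\ Soc.\ 235 (2015).

\bibitem[MR]{MR} B.~Mazur, K.~Rubin, \emph{Diophantine stability}, Amer.\ J.\ Math.\ 140 (2018).

\bibitem[Nek]{Nek} J.~Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 51 (2018).

\bibitem[NT]{NT} J.~Newton, J.~Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math.\ Sigma 4 (2016).

\bibitem[Pin]{Pink} R.~Pink, \emph{On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily--Borel compactification}, Math.\ Ann.\ 292 (1992).

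\bibitem[Roc]{Roche} A.~Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 31 (1998).

\bibitem[Sch]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann.\ of Math.\ 182 (2015).

\bibitem[SW]{SW} C.~Skinner, A.~Wiles, \emph{Residually reducible representations and modular forms}, Publ.\ Math.\ IH\'ES 89 (1999).

\bibitem[Wed]{Wed} T.~Wedhorn, \emph{Congruence relations on some Shimura varieties}, J.\ Reine Angew.\ Math.\ 524 (2000).

\end{thebibliography}

\end{document}
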